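\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\An}{\mathfrak A_n}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ent}{\mathsf H}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\mathbf w}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\br}{\boldsymbol\rho}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Joint equidistribution of words in conjugation invariant random permutations}
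\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $w_1,\dots,w_d$ freely generate a subgroup of a free group such that every larger subgroup has rank greater than $d$. Almost every $d$-tuple of words in more than $d$ letters has this property. We prove that the values of these words at uniform random permutations of size $n$ are, given their signs, asymptotically independent and uniform in total variation. The relative entropy is at most $n^{-\delta}$, where the best previous bound was $O(\sqrt n\log^2n)$. The same holds for permutations drawn from arbitrary conjugacy classes with at most $n^\delta$ cycles, unless the subgroup contains a conjugate of a letter. In particular, the system $w_i(x)=g_i$, $i\le d$, has asymptotically the expected number of solutions in the alternating group for almost all right-hand sides.
\end{abstract}

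\section{Introduction and statement of the results}

This paper is concerned with the whole joint law of several words evaluated at the same random permutations.

Let $\Sn$ and $\An$ be the symmetric and alternating groups on $[n]=\{1,\dots,n\}$, and let $F_k$ be the free group on the letters $x_1,\dots,x_k$. Given words $\bw=(w_1,\dots,w_d)$ and permutations $\bs=(\sigma_1,\dots,\sigma_k)$, substitution produces a tuple $\bw(\bs)\in\Sn^d$. For a single word, the short cycles are well understood.

\begin{theorem}[\cite{Nica,KM}]\label{th:KM}
Let $w$ be a cyclically reduced word which is not a proper power and involves at least two letters. Let $\sigma_1,\dots,\sigma_k$ be independent and conjugation invariant, with $o(\sqrt n)$ cycles of each fixed length in probability. Then, for fixed $m$, the numbers of cycles of $w(\bs)$ of lengths $1,\dots,m$ have the same limiting law as for a uniform permutation.
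\end{theorem}

Nica treated uniform $\sigma_j$. The universality is due to Kammoun and Ma\"ida, who raise the question of the long cycles. One may ask more generally whether \emph{any} statistic other than the signs can tell $\bw(\bs)$ from a uniform tuple. For one word in uniform permutations, this is a well-known question on word maps (see the introduction of \cite{Lar}), and it only involves the cycle type. For $d\ge2$ there is no such reduction, since the simultaneous conjugacy class of a tuple is a labelled $2d$-regular graph on $n$ vertices.

There is also a new obstruction. If the words lie in a subgroup of rank $r$, then $\bw(\bs)$ takes at most $n!^r$ values. This leads to the following notions \cite{DV,Jai}.

\begin{definition}
A subgroup $H\le F_k$ of rank $d$ is \emph{compressed} if every subgroup $J\supseteq H$ has rank at least $d$. It is \emph{strictly compressed} if every subgroup $J\supsetneq H$ has rank greater than $d$.
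\end{definition}

Strict compression means that the primitivity rank of $H$ exceeds $d$, which is decidable \cite{Pud}. For $d=1$ it means that the generator is not a proper power. For $d<k$ it holds for almost all $d$-tuples of words (Proposition \ref{prop:generic}).

Write $\Ent$ for Shannon entropy. The strongest general result on tuples that we know of is Shomroni's.

\begin{theorem}[{\cite[Theorem 3.43]{Sho}}]\label{th:Sho}
If $\bw$ is a basis of a compressed subgroup and $\br$ is uniform on $\Sn^k$, then $d\log n!-\Ent(\bw(\br))=O(\sqrt n\log^2n)$.
\end{theorem}

It follows that $\bw(\br)$ can be made uniform by changing $o(n)$ of its entries, as Alekseev, Schneider and Thom had conjectured \cite{AST}. This gives no control on statistics that are sensitive to a few entries, or on exact solvability of equations. Indeed Theorem \ref{th:Sho} applies to $x_1^2$, although almost no permutation is a square.

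We show that in the strictly compressed case the entropy defect tends to zero once the signs are accounted for. For a random $\mathbf g\in\Sn^d$, let $\widetilde{\mathbf g}$ be the product of $\mathbf g$ with an independent uniform element of $\An^d$. Thus $\widetilde{\mathbf g}$ has the signs of $\mathbf g$ and is otherwise uniform. For a random point $z\in[n]$, put
\[
\DD(\mathbf g)=d\log\frac{n!}2-\Ent(\mathbf g\mid\sgn\mathbf g),\qquad
\DD(\mathbf g,z)=d\log\frac{n!}2+\log n-\Ent(\mathbf g,z\mid\sgn\mathbf g).
\]
The first quantity is the relative entropy of $\mathbf g$ with respect to $\widetilde{\mathbf g}$. The second, which is at least as large, is that of $(\mathbf g,z)$ with respect to $\widetilde{\mathbf g}$ and an independent uniform point. Both are convex functions of the law, and Pinsker's inequality gives $d_{TV}(\mathbf g,\widetilde{\mathbf g})\le\sqrt{\DD(\mathbf g)/2}$.

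\begin{assumption}\label{ass}
The words $w_1,\dots,w_d$ form a basis of a strictly compressed subgroup $H\le F_k$, and $H$ contains no conjugate of a letter $x_j$.
\end{assumption}

Here is our main result.

\begin{theorem}\label{th:main}
Under Assumption \ref{ass}, let $u\in F_k\setminus H$. There is $\delta>0$ such that the following holds for all large $n$. If $\sigma_1,\dots,\sigma_k$ are independent, and each is uniform in a conjugacy class of $\Sn$ with at most $n^\delta$ cycles, then
\[
\DD\big(\bw(\bs)\big)\le\DD\big(\bw(\bs),\,u(\bs)(1)\big)\le n^{-\delta}.
\]
\end{theorem}

So the words are jointly uniform given their signs, and they reveal almost nothing about where any other word sends a given point. As in \cite{KM}, call $\bs$ \emph{conjugation invariant} if its coordinates can be conjugated separately without changing its law.

\begin{corollary}\label{cor:inv}
Under Assumption \ref{ass}, there is $\delta>0$ such that, for large $n$ and every conjugation invariant $\bs$,
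\[
d_{TV}\Big(\bw(\bs),\widetilde{\bw(\bs)}\Big)\le n^{-\delta/2}+\PP(\text{some $\sigma_j$ has more than $n^\delta$ cycles}).
\]
\end{corollary}

This covers Ewens permutations and uniform $n$-cycles. For uniform permutations the condition on the letters disappears, and we get a characterization.

\begin{corollary}\label{cor:unif}
Let $\br$ be uniform on $\Sn^k$, or on $\An^k$. Let $\bw\in F_k^d$ and $H=\langle w_1,\dots,w_d\rangle$. The following are equivalent.
\begin{enumerate}
\item $H$ is strictly compressed of rank $d$.
\item $\DD(\bw(\br))\to0$, and $\DD(\bw(\br),u(\br)(1))\to0$ for every $u\notin H$.
\end{enumerate}
In that case each of these quantities is $O(n^{-\delta})$ for some $\delta>0$. Moreover, for a proportion $1-o(1)$ of the tuples $(g_1,\dots,g_d)\in\An^d$, the system $w_1(x)=g_1,\dots,w_d(x)=g_d$ has $(1+o(1))|\An|^{k-d}$ solutions $x\in\An^k$.
\end{corollary}

In particular, the regular graph generated by $\bw(\bs)$ has, with high probability, every property that the graph of $d$ independent uniform permutations has with high probability. The case $d=1$ describes the long cycles in Theorem \ref{th:KM}, under our stronger assumption on the total number of cycles. Section \ref{sec:opt} discusses the hypotheses and what remains open.

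Convergence in total variation has been obtained by character theory for particular words, such as commutators \cite{GS} and products of two words in disjoint letters \cite{LST}, and for products of two conjugacy classes \cite{CP}. Expectations of stable characters of a general word are estimated in \cite{PP,HP,Cas}.

Our proof has two parts. We encode $\bw(\bs)$ by a randomly relabelled cover $Y$ of a finite graph, in which each point of $[n]$ has one label in every fibre. In Section \ref{sec:poly} we show that $Y$ is close to uniform, provided it is very hard to guess from $Y$ which labels belong to the same point. In Section \ref{sec:proof} we show that this is indeed hard, by following an entropy while points are deleted one at a time.

Both parts rest on Lemma \ref{lem:gap}. It is a strict form of the $\Gamma$-polymatroid theorem \cite[Theorem 1.5]{Sho}, which also underlies Theorem \ref{th:Sho}. Its proof, by Narayanan's principal partitions \cite{Nar}, is the one given in \cite{Sho}. Expansions over quotient graphs go back to \cite{Nica,PP}. Comparing sizes $n$ and $n+1$ while revealing a random number of coordinates is the combination of the cavity and pinning methods \cite{ASS,Mon,CKPZ}. Here the number of revealed coordinates is geometric, which makes the pinning error multiplicative, so that strictness absorbs it.

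\section{Technical lemmas}

Assumption \ref{ass} is in force until Theorem \ref{th:main} is proved. The $\sigma_j$ are independent and uniform in classes with at most $q$ cycles. Constants $C$ depend only on $k,\bw,u$. We write $(n)_m=n(n-1)\cdots(n-m+1)$. For a partition $\theta$ of a set $W$ into $|\theta|$ blocks, we put $\|\theta\|=|W|-|\theta|$.

\begin{itemize}
\item A \emph{labelled graph} is a finite oriented multigraph $(V,E)$ with $E=E_1\sqcup\dots\sqcup E_k$. An edge $e$ goes from $e^-$ to $e^+$, and $\chi=|V|-|E|$. The graph is \emph{folded} if $e\mapsto e^-$ and $e\mapsto e^+$ are injective on each $E_j$. It is \emph{rigid} if it is folded and every label-preserving quotient that identifies two vertices, folded or not, has a smaller $\chi$.

\item The Schreier graph of $H$ has an edge $gH\to x_jgH$ with label $j$ for each coset $gH$ and each $j$. Let $\Gamma=(V,E)$ be the union of the paths from $o=H$ that spell $w_1,\dots,w_d$ and $u^{-1}$, read from right to left. Then $\Gamma$ is folded, its fundamental group is $H$, and $\chi(\Gamma)=1-d$. Let $\widehat\Gamma$ be the disjoint union of $\Gamma$ and $k$ new vertices $*_1,\dots,*_k$, where $*_j$ carries a loop with label $j$. Its vertex set is $\widehat V$.

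\item Let $(\phi_v)_{v\in V}$ be independent uniform permutations, independent of $\bs$. The \emph{label} of a point $i$ is $\phi(i)=(\phi_v(i))_{v\in V}$. Put
\[
Y_e=\phi_{e^+}\,\sigma_j\,\phi_{e^-}^{-1}\qquad(e\in E_j).
\]
Let $\mu$ be the law of $Y\in\Sn^E$, and $\nu$ the uniform law on $\Sn^E$. Both are invariant under the \emph{relabellings} $Y_e\mapsto g_{e^+}Y_eg_{e^-}^{-1}$, $(g_v)\in\Sn^V$.

\item The product of the $Y_e^{\pm1}$ along the path of $w_i$ is $\phi_ow_i(\bs)\phi_o^{-1}$, whose sign is not random. Under $\nu$ these $d$ products are independent and uniform. Let $\nu'$ be $\nu$ conditioned on their having the signs of $\bw(\bs)$. The relative entropy of $\mu$ with respect to $\nu'$ is
\[
D=|E|\log n!-d\log2-\Ent(Y).
\]

\item An \emph{arc} over $e$ is a triple $(e,i,i')$, viewed as an edge from $(e^-,i)$ to $(e^+,i')$ in $V\times[n]$ with the label of $e$. We identify $Y$ with the set of arcs $(e,i,Y_e(i))$. A set $A$ of arcs is \emph{consistent} if it is contained in some element of $\Sn^E$. Let $A_e$ be its set of arcs over $e$, let $X_A=\mathbf 1_{A\subset Y}$, and write $\mu(A),\nu(A)$ for the means of $X_A$. A \emph{polynomial of degree at most $m$} is a real linear combination of the $X_A$ with $|A|\le m$.
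\end{itemize}

\begin{lemma}\label{lem:rigid}
The graphs $\Gamma$ and $\widehat\Gamma$ are rigid. In $\Gamma$, each $E_j$ is a disjoint union of paths.
\end{lemma}

\begin{proof}
Let $Q$ be a quotient of $\widehat\Gamma$, and $Q_0$ the component containing the image of $\Gamma$. The closed paths of $Q_0$ at $o$ spell a subgroup $J\supseteq H$ of rank at most $1-\chi(Q_0)$. If a vertex $gH$ is identified with another vertex $g'H$ or with $*_j$, then $J$ contains $g^{-1}g'$ or $g^{-1}x_jg$. So $J\ne H$ and $\chi(Q_0)\le-d$. Otherwise $Q_0=\Gamma$. Any other component comes from $m\ge1$ vertices $*_j$ and has $\chi=1-m$. Hence $\widehat\Gamma$ is rigid, and therefore so is $\Gamma$.

A cycle in $E_j$ would give a conjugate $y\notin H$ of $x_j$ with a nontrivial power in $H$. The $d+1$ generators of $\langle H,y\rangle$ would satisfy a nontrivial relation, so this group would have rank at most $d$, a contradiction.
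\end{proof}

Call a function $\eps$ on the subsets of a finite set \emph{admissible} if it vanishes on sets of size at most one and $\eps(U\cup U')+\eps(U\cap U')\ge\eps(U)+\eps(U')$. Such a function is superadditive, nonnegative and nondecreasing.

\begin{lemma}\label{lem:gap}
Let $G=(V,E)$ be any rigid graph. Let $\eps$ be admissible on $V$, and $\eps_j$ admissible on $E_j$. Suppose that, for all disjoint $B_1,\dots,B_m\subset E_j$ and both signs,
\begin{equation}\label{eq:compat}
\eps_j\Big(\bigcup_iB_i\Big)-\sum_i\eps_j(B_i)\le\eps\Big(\bigcup_iB_i^\pm\Big)-\sum_i\eps(B_i^\pm).
\end{equation}
Then $\sum_j\eps_j(E_j)\le(1-1/|V|)\,\eps(V)$.
\end{lemma}

\begin{proof}
For $\gamma\ge0$, give a partition $\theta$ of $V$ the score $\sum_{U\in\theta}\eps(U)-\gamma\|\theta\|$. Among the partitions of maximal score, let $\theta_\gamma$ have the fewest blocks. Define $\theta_{j,\gamma}$ on $E_j$ in the same way. The maximal score is continuous and piecewise linear in $\gamma$, with slope $-\|\theta_\gamma\|$. It equals $\eps(V)$ at $0$ and vanishes for large $\gamma$. Hence
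\[
\eps(V)=\int_0^\infty\|\theta_\gamma\|\,d\gamma,\qquad\text{and likewise}\qquad\eps_j(E_j)=\int_0^\infty\|\theta_{j,\gamma}\|\,d\gamma .
\]

Let $B$ be a block of $\theta_{j,\gamma}$. Suppose that $B^-$ meets $m\ge2$ blocks $U_1,\dots,U_m$ of $\theta_\gamma$, which cut $B$ into $B_1,\dots,B_m$. Then
\[
\gamma(m-1)\le\eps_j(B)-\sum_i\eps_j(B_i)\le\eps(B^-)-\sum_i\eps(B^-\cap U_i)\le\eps\Big(\bigcup_iU_i\Big)-\sum_i\eps(U_i).
\]
The first inequality is the optimality of $\theta_{j,\gamma}$. The last follows from admissibility, by adding the $U_i$ to $B^-$ one at a time. Merging the $U_i$ thus does not lower the score, a contradiction. So $B^-$ lies in one block of $\theta_\gamma$, and the same holds for $B^+$.

Our partitions therefore define a quotient $Q$ of $G$. By rigidity,
\[
\|\theta_\gamma\|-\sum_j\|\theta_{j,\gamma}\|=\chi(G)-\chi(Q)\ge\mathbf 1_{\|\theta_\gamma\|>0}\ge\|\theta_\gamma\|/|V|.
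\]
Integrate over $\gamma$.
\end{proof}

\begin{corollary}\label{cor:quot}
Let $A$ be consistent, with endpoints in $W\subset V\times[n]$. Let $\theta$ be a partition of $W$ whose blocks project injectively to $V$. Let $A/\theta$ be the set of labelled edges between blocks induced by $A$, without multiplicities. If $A/\theta$ is folded, then $|A|-|A/\theta|\le(1-1/|V|)\|\theta\|$.
\end{corollary}

\begin{proof}
For a block $y$, let $U_y\subset V$ be its projection. For an edge $f$ of $A/\theta$ with label $j$, the arcs inducing $f$ lie over distinct edges, which form a set $U_f\subset E_j$. Apply Lemma \ref{lem:gap} to $\Gamma$ with
\[
\eps(U)=\sum_y(|U\cap U_y|-1)_+,\qquad\eps_j(B)=\sum_f(|B\cap U_f|-1)_+ .
\]
The contribution of $f$ to the left side of \eqref{eq:compat} is $(\#\{i:B_i\cap U_f\neq\emptyset\}-1)_+$. This is at most the contribution of the block $f^\pm$ to the right side, and $f\mapsto f^\pm$ is injective on edges with label $j$.
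\end{proof}

We also need a good choice of coefficients for a polynomial.

\begin{lemma}\label{lem:harm}
Let $n$ be large. A polynomial $P$ of degree at most $m\le n^{1/3}$ can be written $P=\sum_AT(A)X_A$, over consistent $A$ with $|A|\le m$, so that every $P_B:=\sum_{A\supset B}T(A)X_A$ satisfies
\[
\tfrac12\sum_{A\supset B}T(A)^2n^{-|A|}\le\E_\nu P_B^2\le2\sum_{A\supset B}T(A)^2n^{-|A|}.
\]
\end{lemma}

\begin{proof}
A \emph{line} is the family of consistent sets $A\sqcup\{(e,i,i')\}$ obtained by fixing $A$, $e$ and one of $i,i'$. The sum of $X$ over a nonempty line is $X_A$. Working down from the top degree, we subtract from $T$ its orthogonal projection on the span of the indicators of lines, and compensate in the next lower degree. So we may assume that $T$ sums to zero on every line.

For $\mathbf m=(m_e)$, let $P^{\mathbf m}$ collect the terms with $|A_e|=m_e$ for all $e$. For a consistent $A'$,
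\[
\E_\nu[P^{\mathbf m}\mid A'\subset Y]=\sum_{A^0\subset A'}\ \prod_e\frac1{(n-|A'_e|)_{m_e-|A^0_e|}}\ \sum_{A^1}T(A^0\cup A^1).
\]
Here $A^1$ has $m_e-|A_e^0|\ge0$ arcs over $e$, none of which shares an endpoint with $A'_e$. Order the arcs of $A^1$, and use the zero sums on each of the $2|A^1|$ endpoints in turn. The inner sum becomes the sum over those $A^1$ whose arcs over $e$ go from sources to targets of $A'_e\setminus A^0_e$.

It therefore vanishes if $m_e>|A'_e|$ for some $e$, so the $P^{\mathbf m}$ are orthogonal. If $m_e=|A'_e|$ for all $e$, the term $A^0=A'$ is $T(A')$. The other terms apply to $T$ a symmetric nonnegative matrix with row sums at most $\sum_{i\ge1}(m/(n-2m))^i=o(1)$. Since $\nu(A')=(1+o(1))n^{-|A'|}$, this settles the case $B=\emptyset$.

Given $B\subset Y$, the remaining arcs form independent uniform bijections between sets of size $n-|B_e|$, and $A\mapsto T(B\sqcup A)$ has zero sums on their lines. So the same argument applies to $P_B$.
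\end{proof}

\section{Asymptotics of polynomial statistics}\label{sec:poly}

We first compare $\mu$ and $\nu$ on polynomials. It will be important that the error for a square is relative to its mean.

\begin{theorem}\label{th:poly}
There is $\delta_1\in(0,1)$ such that, for large $n$, for $q\le n^{\delta_1}$, and for every polynomial $P$ of degree at most $n^{\delta_1}$,
\[
|\E_\mu P^2-\E_\nu P^2|\le n^{-\delta_1}\,\E_\nu P^2 .
\]
\end{theorem}

For consistent sets, put
\[
R(A)=\frac{\mu(A)}{\nu(A)},\qquad r(B)=\sum_{A\subset B}(-1)^{|B\setminus A|}R(A),
\]
so that $R(A)=\sum_{B\subset A}r(B)$ and $r(\emptyset)=1$. View $B$ as a graph without isolated vertices, and let $\tau(B)$ be the number of its components that are trees.

\begin{lemma}\label{lem:r}
There is $a\in(0,1/3)$ such that $r(B)^2\le n^{-a|B|-\tau(B)}$ whenever $n$ is large and $q,|B|\le n^a$.
\end{lemma}

\begin{proof}
\emph{Step 1: we have $|r(B)|\le n^{-a_0|B|}$ if $q,|B|\le n^{a_0}$, for a small $a_0>0$.}

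Fix $B\neq\emptyset$, with set of endpoints $W$, and let $A\subset B$. Let $A_j$ be its set of arcs with label $j$. By Lemma \ref{lem:rigid}, $(W,A_j)$ is a disjoint union of paths with at most $|V|$ vertices each. Fix $\gamma_j$ in the class of $\sigma_j$. There are $n^{|W|-|A_j|}$ maps $W\to[n]$ that send every arc of $A_j$ to a pair $(i,\gamma_j(i))$. For a partition $\pi$ of $W$, let $h_j(A,\pi)$ be the proportion of them that are constant on the blocks of $\pi$.

Let $\theta$ be the partition of $W$ into level sets of $(v,i)\mapsto\phi_v^{-1}(i)$. Its blocks project injectively to $V$, and each such partition has probability $\PP(\theta)=(n)_{|\theta|}/\prod_v(n)_{|W_v|}$, where $W_v$ is the part of $W$ over $v$. Each $\sigma_j$ is a uniform conjugate of $\gamma_j$. Conditioning on $\theta$ and using M\"obius inversion in the lattice of partitions, we get
\begin{equation}\label{eq:exp}
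n^{|A|}\mu(A)=\sum_\theta\ \sum_{\pi_1,\dots,\pi_k\ge\theta}\PP(\theta)\Big(\frac{n^{|W|}}{(n)_{|\theta|}}\Big)^k\,\mathbf 1_{A/\theta\text{ folded}}\prod_j\mathrm{Mob}(\theta,\pi_j)\,h_j(A,\pi_j).
\end{equation}
The indicator can be inserted because $A\subset Y$ is impossible otherwise. Call $p=\sum_j\|\pi_j\|$ the \emph{order} of a term. A nonzero term is at most $C|W|^pQ$ in absolute value, where
\[
Q=n^{(k-1)\|\theta\|}\prod_jh_j(A,\pi_j).
\]
We bound $Q$ in two ways.

First, group the paths of $(W,A_j)$ that meet a nonsingleton block of $\pi_j$ into the clusters connected by $\pi_j$. There are at least $\|\pi_j\|/|V|$ such paths. A cluster of $m\ge2$ paths contributes a factor at most $n^{1-m}\le n^{-m/2}$ to $h_j$. A cluster of one path must be sent into a cycle of $\gamma_j$ of length at most $|V|$, and contributes at most $q|V|/n\le n^{-1/2}$. Hence
\[
Q\le n^{k\|\theta\|-p/(2|V|)}.
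\]

Second, $h_j(A,\pi_j)\le h_j(A,\theta)$. The folded graph $A_j/\theta$ consists of $|\theta|-|A_j/\theta|$ paths and of at most $\|\theta\|$ cycles, since each cycle contains a nonsingleton block. A cycle can be mapped in at most $q|W|$ ways. By Corollary \ref{cor:quot}, for small $a_0$,
\[
Q\le n^{-\|\theta\|+|A|-|A/\theta|}(q|W|)^{k\|\theta\|}\le n^{-\|\theta\|/(2|V|)}.
\]
Multiplying the first bound by the $2k|V|$-th power of the second gives $Q\le n^{-a_1p}$, where $1/a_1=2|V|(2k|V|+1)$.

As a function of $A$, a term of \eqref{eq:exp} depends only on the presence of the arcs in those paths of $B_j$ that meet a nonsingleton block of $\pi_j$, for $j\le k$. There are at most $Cp$ such arcs. Similarly,
\[
\frac1{n^{|A|}\nu(A)}=\prod_e\frac{(n)_{|A_e|}}{n^{|A_e|}}=\sum_\varrho\mathrm{Mob}(0,\varrho)\,n^{-\|\varrho\|}\,\mathbf 1_{\text{the nonsingleton blocks of $\varrho$ lie in $A$}},
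\]
where $\varrho$ ranges over the partitions of $B$ refining $(B_e)_e$. Give such a term the order $\|\varrho\|$, and multiply the two expansions.

For each total order $p$, we obtain at most $|W|^{Cp}$ terms of $R(A)$. Each is bounded by $C|W|^pn^{-a_1p}$ and depends on at most $Cp$ arcs. The alternating sum defining $r(B)$ kills every term that does not depend on all the arcs of $B$. Thus
\[
|r(B)|\le C\,2^{|B|}\sum_{p\ge|B|/C}\big(|W|^Cn^{-a_1}\big)^p,
\]
which proves the claim for small $a_0$.

\emph{Step 2: tree components.} Put $a=a_0/3$ and let $q,|B|\le n^a$. Let $\alpha=(e,i,i_0)$ be an arc at a leaf of a tree component of $B$. By symmetry, suppose that the leaf is $(e^+,i_0)$. Put $\alpha_z=(e,i,z)$. For $A\subset B\setminus\{\alpha\}$, summing over the values of $Y_e(i)$ gives
\[
\sum_{z:\ A\cup\{\alpha_z\}\text{ consistent}}\big(R(A\cup\{\alpha_z\})-R(A)\big)=0 .
\]
Let $O$ be the set of $z\ne i_0$ such that $(e^+,z)\in W$. For $z\notin O$, relabelling shows that $R(A\cup\{\alpha_z\})=R(A\cup\{\alpha\})$. Taking the alternating sum over $A$, we find
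\[
(n-|O|)\,r(B)=\sum_{z\in O}\pm\,r(B^z).
\]
Here $B^z$ is obtained from $B$ by deleting $\alpha$, deleting the arc over $e$ that ends at $(e^+,z)$ if there is one, and adding $\alpha_z$.

This operation affects at most two components. If these are two trees, it turns them into a nonempty forest. Hence $\tau(B^z)\ge\tau(B)-1$, and also $|B^z|\le|B|$. As $|r|\le1$ by Step 1, induction gives $|r(B)|\le(4n^{a-1})^{\tau(B)}$. Multiply this by the bound of Step 1 and use $\tau(B)\le|B|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poly}]
Let $\delta_1=a/10$ and $m=\lfloor n^{\delta_1}\rfloor$, and write $P$ as in Lemma \ref{lem:harm}. We have $\E_\mu X_AX_{A'}=\E_\nu[X_AX_{A'}\sum_{B\subset A\cup A'}r(B)]$ and
\[
\mathbf 1_{B\subset A\cup A'}=\sum_{B_1\cup B_2=B}(-1)^{|B_1\cap B_2|}\mathbf 1_{B_1\subset A}\mathbf 1_{B_2\subset A'}.
\]
Therefore
\[
\E_\mu P^2=\E_\nu\sum_{B_1,B_2\subset Y}(-1)^{|B_1\cap B_2|}\,r(B_1\cup B_2)\,P_{B_1}P_{B_2}.
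\]
The pair $(\emptyset,\emptyset)$ contributes $\E_\nu P^2$. By Cauchy--Schwarz, the other pairs contribute at most $\E_\nu[\Lambda\sqrt G]$ in absolute value, where
\[
\Lambda=\sum_Bm^{-|B|}P_B^2,\qquad G=\sum_{B\subset Y,\ 1\le|B|\le2m}(3m^2)^{|B|}r(B)^2 .
\]
Lemma \ref{lem:harm} gives $\E_\nu\Lambda\le4(1+1/m)^m\E_\nu P^2\le12\,\E_\nu P^2$. We also have the pointwise bounds $\Lambda\le n^{Cm}\E_\nu P^2$ and $G\le n^{Cm}$.

By Lemma \ref{lem:r}, splitting $B$ into components, we have $G\le e^{G'}-1$, where $G'$ is the sum of $n^{-a|B|/2-\tau(B)}$ over nonempty connected $B\subset Y$. Since $Y$ has bounded degree, at most $C^i$ connected sets of $i$ arcs contain a given vertex. So trees contribute $O(n^{-a/2})$ to $G'$, and sets with more than $4/a$ arcs contribute $O(1/n)$. Every remaining set contains a cycle of length at most $4/a$. If $Y$ has at most $n^{a/4}$ such cycles, it follows that $G=O(n^{-a/4})$.

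Otherwise, $Y$ contains $i=\lfloor n^{a/4}/C\rfloor$ disjoint such cycles. Under $\nu$, the expected number of these families is at most $C^i/i!$. This event thus contributes at most $n^{Cm}(C^i/i!)\,\E_\nu P^2$, which is negligible. The total error is $O(n^{-a/8})\,\E_\nu P^2$.
\end{proof}

We deduce a criterion for $D$ to be small. For independent uniform points $I,I'$, put
\[
\iota=2|V|\log n-\Ent\big(\phi(I),\phi(I')\mid Y\big).
\]

\begin{proposition}\label{prop:smooth}
Let $\delta_2=\delta_1/20$. If $n$ is large, $q\le n^{\delta_2}$ and $\iota\le n^{\delta_2-1}$, then $D\le n^{-\delta_2}$.
\end{proposition}

\begin{proof}
Call $(I\ I')$ a \emph{lazy transposition}; it is the identity when $I=I'$. Its mean in the irreducible representation indexed by a Young diagram $\lambda$ is the scalar $\frac1n+\frac2{n^2}\sum_{(i,i')\in\lambda}(i'-i)$, see \cite{DS}. Summing along rows, or along columns, shows that
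\begin{equation}\label{eq:eig}
\text{this scalar lies in }[-\lambda'_1/n,\ \lambda_1/n],
\end{equation}
where $\lambda_1$ and $\lambda'_1$ are the lengths of the first row and the first column.

Let $Z=2^{-d}d\mu/d\nu$, so that $D=\E_\mu\log Z$. Let $g(Y,z,z')$ be the conditional density of $(\phi(I),\phi(I'))$ given $Y$, relative to the uniform law, so that $\iota=\E\log g$. Let $\Theta_j$ act on triples $(Y,z,z')$ by
\[
Y_e\mapsto(z_{e^+}\ z'_{e^+})\,Y_e\,(z_{e^-}\ z'_{e^-})\qquad(e\in E_j),
\]
leaving everything else unchanged. This involution preserves the uniform law. It also preserves the law of $(Y,\phi(I),\phi(I'))$, since it amounts to conjugating $\sigma_j$ by $(I\ I')$. Hence
\begin{equation}\label{eq:rev}
(Zg)\circ\Theta_j=Zg .
\end{equation}

\emph{Step 1: $f=\sqrt Z$ is close to a polynomial.} Relative entropy dominates the squared Hellinger distance, so $\|f\sqrt g-f\|_2^2\le\iota$ for the uniform law. By \eqref{eq:rev}, $\|f\circ\Theta_j-f\|_2^2\le4\iota$.

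Fix $j$, and let $\Sn^V$ act by relabelling only the edges of $E_j$. Let $U_v$ be the operator on $L^2(\nu)$ that averages over a lazy transposition acting at $v$. We have shown that $\langle f,(1-\prod_vU_v)f\rangle\le2\iota$. The $U_v$ are commuting self-adjoint contractions, so $1-U_v^2\le2(1-\prod_{v'}U_{v'})$. Thus, if $h$ is a product of two independent lazy transpositions, acting by $h$ at one vertex changes $f$ by $O(\sqrt\iota)$ in $L^2$.

For $e\in E_j$, we can replace $Y_e$ by $hY_e$ as follows. Act by $h$ at $e^+$. This disturbs the next edge $e'$ of the path of $E_j$, if there is one. Restore it by acting at $e'^+$, and continue to the end of the path. At each of these at most $|V|$ steps, the current configuration is uniform and independent of $h$. We act by a conjugate of $h$ by a function of this configuration, so the acting element has the law of $h$ and is independent of the configuration. Hence replacing $Y_e$ by $hY_e$ also changes $f$ by $O(\sqrt\iota)$.

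Decompose $f$ into isotypic components, indexed by $(\lambda^e)_{e\in E}$. By \eqref{eq:eig}, those for which some $\lambda^e$ has $\max(\lambda_1,\lambda'_1)<n-n^{\delta_1}/|E|$ have total squared norm $O(n^{1-\delta_1}\iota)$. A representation with $\lambda_1\ge n-m$ occurs in the action on $m$-tuples, so its coefficients are polynomials of degree at most $m$. Transposing $\lambda$ multiplies them by the sign. Let
\[
\Sigma=\{Y:\sgn Y_e=\sgn\sigma_j\text{ for all $j$ and all }e\in E_j\},
\]
and let $\mu_\Sigma,\nu_\Sigma$ be the laws conditioned on $\Sigma$. We have found a polynomial $P$ of degree at most $n^{\delta_1}$ with $\|f-P\|_{L^2(\nu_\Sigma)}\le Cn^{-\delta_1/4}$.

\emph{Step 2: $Z$ is usually close to $1$.} Relabellings preserve $Z$ and permute transitively the $2^{|V|-1}$ cosets of $\An^E$ charged by $\mu$. So $Z=d\mu_\Sigma/d\nu_\Sigma$ on $\Sigma$, and $Z$ has the same law under $\mu$ and $\mu_\Sigma$. Any $n-2$ values of a uniform permutation are independent of its sign. Applied to the $\phi_v^{-1}$ and to the $Y_e$, this shows that conditioning on $\Sigma$ changes neither $\E_\mu P^2$ nor $\E_\nu P^2$. By Theorem \ref{th:poly},
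\[
\E_{\nu_\Sigma}[Z\min(Z,3)]\le\E_{\nu_\Sigma}[ZP^2]+3\,\E_{\nu_\Sigma}|f^2-P^2|\le1+Cn^{-\delta_1/4}.
\]
The function $y\min(y,3)-2y+1$ equals $(y-1)^2$ for $y\le3$, and $y+1$ for $y>3$. Therefore
\begin{equation}\label{eq:tv}
\E_{\nu_\Sigma}\big[(Z-1)^2\mathbf 1_{Z\le3}\big]+\mu(Z>3)\le Cn^{-\delta_1/4}.
\end{equation}

\emph{Step 3: large values of $Z$.} By relabelling invariance, $\log Z(Y)$ is a function of $\bs$ alone. By \eqref{eq:eig}, conjugation by a lazy transposition has spectral gap at least $1/n$ on each class. The Poincar\'e inequality on the product of the classes, together with \eqref{eq:rev}, gives
\[
\Var_\mu(\log Z)\le n\sum_j\E(\log g-\log g\circ\Theta_j)^2\le4kn\,\E\log^2g\le Cn\,\iota\log n .
\]
In the last step we used $y\log^2y\le C(\log n)(y\log y-y+1)$ for $0\le y\le n^{2|V|}$. Now $D=\E_{\nu_\Sigma}[Z\log Z-Z+1]$. Splitting at $Z=3$, and using \eqref{eq:tv} and Cauchy--Schwarz, we get
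\[
D\le Cn^{-\delta_1/4}+\E_\mu[\mathbf 1_{Z>3}\log Z]\le Cn^{-\delta_1/4}+Cn^{-\delta_1/8}\Big(D+\sqrt{n^{\delta_2}\log n}\Big).
\]
Hence $D\le Cn^{-\delta_1/10}\sqrt{\log n}\le n^{-\delta_2}$.
\end{proof}

\section{Proof of Theorem \ref{th:main} and Corollaries \ref{cor:inv} and \ref{cor:unif}}\label{sec:proof}

We now let the size vary, and keep track of the individual cycles.

\begin{itemize}
\item A \emph{profile} of size $n$ is an array $\ell=(\ell_t)$ of nonnegative integers, indexed by $t=(j,c)\in[k]\times[q]$, with $\sum_c\ell_{j,c}=n$ for every $j$. Independently for each $j$, we draw uniformly a permutation $\sigma_j$ together with a colouring $\kappa_j:[n]\to[q]$, such that the points of colour $c$ form one cycle of length $\ell_{j,c}$. We call it the cycle $(j,c)$; it may be empty. We write $D(\ell)$ and $\iota(\ell)$ for the quantities above.

\item A \emph{pin} of type $t$ is the label of a uniform point of the cycle $t$. If this cycle is empty, it is an independent uniform element of $[n]^V$. Given integers $s=(s_t)$ with sum $|s|$, let $M$ consist of $Y$ and of $s_t$ independently sampled pins of each type $t$. Put
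\[
\Psi(\ell,s)=|E|\log n!-d\log2+|s||V|\log n-\Ent(M).
\]
This is a relative entropy, so it is nonnegative, and $\Psi(\ell,0)=D(\ell)$.

\item For an independent uniform point $I$, put $\zeta_v=\phi_v(I)$ for $v\in V$, and $\zeta_{*_j}=\kappa_j(I)$. Each single $\zeta_v$, $v\in\widehat V$, is independent of $M$. So
\[
\eps_{\ell,s}(U)=\sum_{v\in U}\Ent(\zeta_v)-\Ent\big((\zeta_v)_{v\in U}\mid M\big)
\]
is admissible on $\widehat V$. We put $\eps(\ell,s)=\eps_{\ell,s}(\widehat V)$.

\item For $t=(j,c)$, let $\xi_t$ consist of the coordinates in $E_j^-$ of a new pin of type $t$; if the cycle $t$ is empty, let $\xi_t$ be constant. Put
\begin{align*}
K_t(\ell,s)&=\Psi(\ell,s+1_t)-\Psi(\ell,s)=|V|\log n-\Ent(\text{new pin of type }t\mid M),\\
K'_t(\ell,s)&=|E_j|\log n-\Ent(\xi_t\mid M).
\end{align*}
\end{itemize}

The quantities $\eps,K_t,K'_t$ lie in $[0,C\log n]$ and are nondecreasing in $s$. Moreover $K'_t\le K_t$ if $\ell_t>0$. Let $\eta=1/(4|\widehat V|)$.

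\begin{lemma}\label{lem:contract}
For all $\ell$ and $s$, we have $\sum_t\frac{\ell_t}nK'_t\le(1-4\eta)\,\eps$ and $\sum_t\frac{\ell_t}nK_t\le k\,\eps$.
\end{lemma}

\begin{proof}
Conditioning on $\kappa_j(I)$ gives
\[
\sum_c\frac{\ell_{j,c}}nK'_{j,c}=\eps_{\ell,s}(E_j^-\cup\{*_j\}),\qquad\sum_c\frac{\ell_{j,c}}nK_{j,c}=\eps_{\ell,s}(V\cup\{*_j\}).
\]
The second assertion follows. For the first, note that $\sigma_j(I)$ is also an independent uniform point. It satisfies $\kappa_j(\sigma_jI)=\kappa_j(I)$ and $\phi_{e^+}(\sigma_jI)=Y_e(\phi_{e^-}(I))$ for $e\in E_j$. Hence $\eps_{\ell,s}(B^-)=\eps_{\ell,s}(B^+)$ for every set $B$ of edges of $\widehat\Gamma$ with label $j$. Call this value $\eps_j(B)$, and apply Lemma \ref{lem:gap} to $\widehat\Gamma$.
\end{proof}

The next lemma describes the deletion of one point.

\begin{lemma}\label{lem:step}
Let $\ell$ have size $n+1\ge3$. Choose types $t_j=(j,c_j)$, $j\le k$, independently with probabilities $\ell_{t_j}/(n+1)$, and let $\ell'=\ell-\sum_j1_{t_j}$. Then
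\[
\Psi(\ell,s)+\eps(\ell,s)\le\E\Big[\Psi(\ell',s)+|E|\log n-\Ent_{\ell',s}(\xi_{t_1},\dots,\xi_{t_k}\mid M)\Big]+C|s|\frac{\log n}n,
\]
where the entropy is computed in the model $(\ell',s)$ with the types fixed.
\end{lemma}

\begin{proof}
Realize $\mathbf c=(c_j)$ as the colours of $I$, and let $z=\phi(I)$. The $c_j$ are independent, so the definition of $\eps$ gives
\begin{equation}\label{eq:back}
\Ent(M,z\mid\mathbf c)=\Ent(M)+|V|\log(n+1)-\eps(\ell,s).
\end{equation}
Delete $I$ from its cycle in each $\sigma_j$, delete the value $z_v$ from each $\phi_v$, and renumber the remaining points and values in increasing order. Resample in this reduced model every pin that shares a coordinate with $z$. Let $M'$ be the resulting observation. Given $\mathbf c$, it has the law of $M$ in the model $(\ell',s)$.

Given $\mathbf c$ and the reduced model, the predecessors $\sigma_j^{-1}(I)$ are independent and uniform in the reduced cycles $t_j$, whenever these are nonempty. Use their labels to define $\xi=(\xi_{t_j})_j$. The label $z$ is uniform and independent of $(\mathbf c,M',\xi)$. Thus
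\[
\Ent(M',\xi,z\mid\mathbf c)=\Ent(M'\mid\mathbf c)+\Ent(\xi\mid M',\mathbf c)+|V|\log(n+1).
\]

On the other hand, $(M,z,\mathbf c)$ determines $(M',\xi,z)$ apart from the new values of the resampled pins. Indeed, before renumbering, the coordinate of $\xi$ for the edge $e$ is $Y_e^{-1}(z_{e^+})$, and the reduced $Y_e$ sends it to $Y_e(z_{e^-})$. On average at most $|s||V|/n$ pins are resampled. So
\[
\Ent(M',\xi,z\mid\mathbf c)\le\Ent(M,z\mid\mathbf c)+C|s|(\log n)/n .
\]
Combine the last two displays with \eqref{eq:back}. In the definition of $\Psi$, the normalizations at sizes $n+1$ and $n$ differ by $|E|\log(n+1)+|s||V|\log(1+1/n)$. This gives the inequality with $|E|\log(n+1)$ in place of $|E|\log n$, a difference of at most $|E|/n$. It is absorbed in the error term with the convention, used for error terms from now on, that $|s|$ stands for $\max(|s|,1)$.
\end{proof}

We now make $s$ random. Fix a set $\LL$ of \emph{marked} types and a real $S\ge S_0$, where the constant $S_0\ge8$ satisfies $(1+1/S_0)^k\le1+\eta$. Let $s_t=0$ for $t\notin\LL$. For $t\in\LL$, let the $s_t$ be independent and geometric on $\{0,1,\dots\}$ with mean $S$. A bar denotes the mean over $s$. For $t\in\LL$ and any function $F\ge0$,
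\begin{equation}\label{eq:geom}
\E F(s+1_t)\le(1+1/S)\,\E F(s).
\end{equation}
Consequently
\begin{equation}\label{eq:pins}
\bar K_t\le\bar\Psi/S\quad(t\in\LL),\qquad\qquad\bar\Psi\le D+S\sum_{t\in\LL}\bar K_t .
\end{equation}
The first bound is \eqref{eq:geom} for $F=\Psi$. For the second, add the pins one at a time, and use the monotonicity of $K_t$ together with $\PP(s_t>i)=S\,\PP(s_t=i)$.

Starting from a profile $\ell^N=\ell$ of size $N$, repeat the deletion of Lemma \ref{lem:step}. This gives random profiles $\ell^n$ of each size $n\le N$. The variable $\ell_t^n$ is hypergeometric, so by \cite{Hoe},
\begin{equation}\label{eq:hoe}
\PP(\ell^n_t<\ell_t/2)\le e^{-\ell_t/8}\qquad(n\ge3N/4).
\end{equation}
Put $\eps_n=\E\,\bar\eps(\ell^n)$ and $\Phi_n=\E\,\bar\Psi(\ell^n)+\eps_n$. The key fact is that $\Phi_n$ is almost decreasing in $n$.

\begin{proposition}\label{prop:mono}
Suppose that $\sum_{t\notin\LL}\ell_t\le\sqrt N$ and $2\le N/2\le m<N$. Then
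\[
\Phi_N+\eta\sum_{n=m}^{N-1}\eps_n\le\Phi_m+CqS\,\frac{N-m}N\log N+2\sum_{n=m}^{N-1}\sum_t\E\big[\Delta_{n,t}\,\bar K'_t(\ell^n)\big],
\]
where $0\le\Delta_{n,t}\le1$ and $\E\Delta_{n,t}\le\min\big(\frac{\ell_t}N,\frac C{N-n}\big)$. In particular, the last term is at most $Cq\log^2N$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:step} between sizes $n+1$ and $n$. With probability at least $1-1/N$, at most one of $t_1,\dots,t_k$ is unmarked. In that case, expand $\Ent(\xi_{t_1},\dots,\xi_{t_k}\mid M)$ by the chain rule, with the unmarked type last. Replacing the earlier $\xi_{t_i}$ in each conditioning by whole pins can only lower the entropy. So, by \eqref{eq:geom}, the mean over $s$ of $|E|\log n-\Ent(\xi_{t_1},\dots,\xi_{t_k}\mid M)$ is at most $(1+\eta)\sum_j\bar K'_{t_j}(\ell^n)$. In the other case we bound it by $|E|\log n$.

By exchangeability of the deletions, given $\ell^n$, the type $t$ is among the $t_j$ with probability $p'_t=(\ell_t-\ell_t^n)/(N-n)$. Therefore
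\[
\Phi_{n+1}\le\Phi_n-\eps_n+(1+\eta)\,\E\sum_tp'_t\bar K'_t(\ell^n)+CqS\frac{\log N}N .
\]
Let $p_t=\ell^n_t/n$ and $\Delta_{n,t}=(p'_t-(1+\eta)p_t)_+$. Lemma \ref{lem:contract} and the inequality $(1+\eta)^2(1-4\eta)\le1-\eta$ give the stated bound after summation over $n$.

Finally, $p'_t$ has mean $y=\ell_t/N$ and variance at most $y/(N-n)$, and $p'_t-p_t=\frac Nn(p'_t-y)$. If $\Delta_{n,t}>0$, then $p'_t>y>0$ and
\[
\Delta_{n,t}=(1+\eta)(p_t'-p_t)-\eta p'_t\le4(p'_t-y)-\eta y\le\frac{4(p'_t-y)^2}{\eta y}.
\]
Together with $\Delta_{n,t}\le p'_t$, this gives both bounds on $\E\Delta_{n,t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We write $N$ for the size and use Proposition \ref{prop:mono} with three choices of parameters.

\emph{Step 1: every profile of size $N\ge2$ satisfies}
\begin{equation}\label{eq:crude}
D(\ell)\le Cq\log^3N.
\end{equation}
For $N\ge4$, mark all types, and take $S=S_0$ and $m=\lceil N/2\rceil$. By Proposition \ref{prop:mono} and \eqref{eq:pins},
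\[
D(\ell)\le\Phi_N\le\E D(\ell^m)+Cq\log^2N.
\]
Iterating $O(\log N)$ times proves \eqref{eq:crude}. By \eqref{eq:pins}, it follows that, for any $\LL$ and $S$,
\begin{equation}\label{eq:crude2}
\Phi_m\le CqS\log^3N .
\end{equation}

\emph{Step 2: suppose that $S^3\le N$, that $\ell_t\ge S^3$ for $t\in\LL$, and that $\sum_{t\notin\LL}\ell_t\le\sqrt N$. Then}
\begin{equation}\label{eq:K}
\bar K_t(\ell)\le Cq\,S^{-1}\log^3N\qquad(t\in\LL).
\end{equation}
Take $m=N-\lceil N/S\rceil$. On $[m,N]$, and on any $[n,N]$ with $n\ge m$, the error terms of Proposition \ref{prop:mono} are $O(q\log^2N)$. By \eqref{eq:crude2}, some $n\in[m,N)$ has $\eps_n\le CqS^2N^{-1}\log^3N$. Lemma \ref{lem:contract} and \eqref{eq:hoe} give
\[
S\sum_{t\in\LL}\E\bar K_t(\ell^n)\le S\,\frac{2kN}{S^3}\,\eps_n+CqSe^{-S^3/8}\log N\le Cq\log^3N .
\]
So $\Phi_n\le Cq\log^3N$, by \eqref{eq:pins} and \eqref{eq:crude}. Proposition \ref{prop:mono}, started from $n$, gives $\Phi_N\le Cq\log^3N$. Now \eqref{eq:K} follows from \eqref{eq:pins}.

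\emph{Step 3: $\Phi_N$ is small.} Let $\delta=\delta_2/30$ and $q\le N^\delta$, with $N$ large. Mark the types with $\ell_t\ge2N^{12\delta}$, so that $\sum_{t\notin\LL}\ell_t\le2kN^{13\delta}$. Take $S=S_0$ and $m=N-\lceil N^{1-15\delta}\rceil$.

By \eqref{eq:hoe}, outside an event of probability smaller than any power of $N$, all marked types have $\ell^n_t\ge N^{12\delta}$ for all $n\ge m$. The exceptional event is negligible in what follows. Outside it, Step 2 applies to $\ell^n$ with the mean $N^{4\delta}$. Since $K_t$ is nondecreasing in $s$, lowering the mean to $S_0$ preserves the bound. Thus
\begin{equation}\label{eq:K2}
\bar K'_t(\ell^n)\le\bar K_t(\ell^n)\le CN^{-3\delta}\log^3N\qquad(t\in\LL,\ n\ge m).
\end{equation}
In Proposition \ref{prop:mono}, use \eqref{eq:K2} and $\E\Delta_{n,t}\le C/(N-n)$ for marked types, and $\E\Delta_{n,t}\le\ell_t/N$ for the others. The error terms on $[m,N]$, and on any $[n,N]$ with $n\ge m$, are then $O(N^{-2\delta}\log^4N)$.

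By \eqref{eq:crude2}, some $n\in[m,N)$ has $\eps_n\le N^{17\delta-1}$. By Markov's inequality, $\bar\eps(\ell^n)\le N^{20\delta-1}$ with probability at least $1-N^{-3\delta}$. Conditioning on $\kappa_1(I')$, we have
\[
\iota(\ell^n)\le2\big(|V|\log n-\Ent(\phi(I)\mid Y,\phi(I'))\big)\le2\sum_c\frac{\ell^n_{1,c}}n\,\eps(\ell^n,1_{(1,c)})\le4\bar\eps(\ell^n)+CN^{13\delta-1}\log N,
\]
because $\PP(s_t\ge1)\ge1/2$ for marked $t$. So Proposition \ref{prop:smooth} gives $D(\ell^n)\le n^{-\delta_2}$ with probability at least $1-N^{-3\delta}$. Using \eqref{eq:crude} on the complement, we get $\E D(\ell^n)\le CN^{-2\delta}\log^3N$. By \eqref{eq:pins} and \eqref{eq:K2}, the same bound holds for $\Phi_n$. Proposition \ref{prop:mono}, started from $n$, yields
\[
\Phi_N\le CN^{-2\delta}\log^4N\le N^{-\delta}.
\]

\emph{Step 4: back to the words.} Let $z=\phi(I)$. The relative entropy of $(Y,z)$ with respect to the product of $\nu'$ and the uniform law is $D(\ell)+\eps_{\ell,0}(V)\le\Phi_N$. The tuple $\bs'=(\phi_o\sigma_j\phi_o^{-1})_j$ has the law of $\bs$ and is independent of $z_o$. The products of $Y$ along the paths of the $w_i$ form $\bw(\bs')$. If $U$ is the product along the path of $u^{-1}$, which ends at a vertex $v\ne o$, then $U^{-1}(z_v)=u(\bs')(z_o)$.

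Conjugate by the transposition $(1\ z_o)$. We obtain a function of $(Y,z)$ with the law of $(\bw(\bs),u(\bs)(1))$. Under the reference law, the same function is uniform on the product of the appropriate coset of $\mathfrak A_N^d$ with $[N]$. Relative entropy does not increase under a map, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Given their classes, the $\sigma_j$ are independent and uniform in them. Apply Theorem \ref{th:main} with $u=x_1$, then Pinsker's inequality, and average over the classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unif}]
Assume 1. Embed $F_k$ as a free factor of $F_{2k}=\langle y_1,y'_1,\dots,y_k,y'_k\rangle$ by $x_j=y_jy'_j$. Abelianizing shows that $H$ contains no conjugate of a letter of $F_{2k}$. If $H\subsetneq J\le F_{2k}$, then $J\cap F_k$ is a free factor of $J$. Either it is larger than $H$, or $H$ is a proper free factor of $J$. In both cases $J$ has rank greater than $d$. So Assumption \ref{ass} holds in $F_{2k}$.

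Substitute independent uniform elements of $\Sn$, or of $\An$, for the $2k$ letters, and condition on their classes. The mean of $2^{\#\text{cycles}}$ on $\Sn$ is $n+1$, so one of them has more than $n^\delta$ cycles with probability $O(n2^{-n^\delta})$. As $\DD$ is convex and always $O(n\log n)$, Theorem \ref{th:main} gives 2 with a polynomial rate. The count of solutions follows from Pinsker's and Markov's inequalities.

Conversely, if $H$ has rank less than $d$, then $\bw(\br)$ takes at most $n!^{d-1}$ values, and $\DD(\bw(\br))\to\infty$. If $J\supsetneq H$ has rank at most $d$, take $u\in J\setminus H$. Then $(\bw(\br),u(\br)(1))$ takes at most $n!^d$ values, so $\DD(\bw(\br),u(\br)(1))\ge\log n-d\log2$.
\end{proof}

\section{Discussion about optimality}\label{sec:opt}

\subsection{The assumption on the words}

Both parts of Assumption \ref{ass} are necessary for the conclusion of Theorem \ref{th:main} to hold for every $u\notin H$. For strict compression, this is the counting argument just given. If $H$ contains a conjugate of $x_j$, this element is primitive in $H$, so its value ought to be almost uniform given its sign. But it always lies in the class of $\sigma_j$.

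The assumption is also generic, by the method of Arzhantseva and Ol'shanskii \cite{AO}.

\begin{proposition}\label{prop:generic}
If $d<k$, then $d$ independent uniform reduced words of length $m$ satisfy Assumption \ref{ass} with probability tending to $1$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Consider a folded graph of rank less than $k$ that is covered by reduced closed paths at a base point. Its degrees are at most $2k-1$. The base point and the vertices of degree at least $3$ cut it into at most $3k$ segments. So at most $m^{O(1)}(2k)^{\beta m}(2k-2)^m$ reduced words of length $m$ are read from the base point in such graphs with at most $\beta m$ edges. For a small $\beta>0$, with high probability no $w_i$ is among them. Also with high probability, no word of length at least $\beta m/(3k)$ has two disjoint occurrences, up to inversion, in $w_1,\dots,w_d$.

Let $J\supseteq H$ have rank less than $k$, and let $\Delta$ be the subgraph of its Schreier graph covered by some of the $w_i$. One segment of $\Delta$ has more than $\beta m/(3k)$ edges, so it is crossed only once, say by $w_i$. Removing it leaves a connected graph $\Delta'$ that carries the other words, and $\pi_1(\Delta)=\pi_1(\Delta')*\langle w_i\rangle$. By induction on the number of words, $\bw$ extends to a basis of $J$. Hence $H$ is strictly compressed of rank $d$.

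Finally, folding the bouquet of the $w_i$ only identifies initial and final pieces shorter than $\beta m/(3k)$. It creates no loop, so $H$ contains no conjugate of a letter.
\end{proof}

\subsection{What remains open}

We have not optimized $\delta$, which depends on the words. Some restriction on the cycles is needed, since classes with $\sqrt n$ fixed points already change the number of fixed points of $\sigma_1\sigma_2$. We do not know whether Theorem \ref{th:main}, without the rate, holds for all $d$ when only the short cycles are restricted, as in Theorem \ref{th:KM}.

We also do not know whether the condition on $u$ can be dropped from Corollary \ref{cor:unif}, that is, whether $\DD(\bw(\br))\to0$ alone forces strict compression. It does for $d=1$, because almost no permutation is an $m$-th power for a fixed $m\ge2$. In general it forces $H$ to be compressed of rank $d$, so only subgroups that are properly contained in one of the same rank are in question.

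\begin{thebibliography}{99}\small
\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} 68 (2003).
\bibitem{AST} V. Alekseev, J. Schneider and A. Thom, On the asymptotic equidistribution of word values in symmetric groups, arXiv:2507.13928.
\bibitem{AO} G. N. Arzhantseva and A. Yu. Ol'shanskii, The class of groups all of whose subgroups with lesser number of generators are free is generic, \emph{Math. Notes} 59 (1996).
\bibitem{Cas} E. Cassidy, Random permutations acting on $k$-tuples have near-optimal spectral gap for $k=\mathrm{poly}(n)$, arXiv:2412.13941.
\bibitem{CP} S. Chmutov and B. Pittel, On a surface formed by randomly gluing together polygonal discs, \emph{Adv. in Appl. Math.} 73 (2016).
\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, \emph{Adv. Math.} 333 (2018).
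\bibitem{DS} P. Diaconis and M. Shahshahani, Generating a random permutation with random transpositions, \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981).
\bibitem{DV} W. Dicks and E. Ventura, \emph{The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195, AMS, 1996.
\bibitem{GS} S. Garion and A. Shalev, Commutator maps, measure preservation, and $T$-systems, \emph{Trans. Amer. Math. Soc.} 361 (2009).
\bibitem{HP} L. Hanany and D. Puder, Word measures on symmetric groups, arXiv:2009.00897.
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).
\bibitem{Jai} A. Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid, preprint, 2024.
\bibitem{KM} M. S. Kammoun and M. Ma\"ida, Small cycle structure for words in conjugation invariant random permutations, arXiv:2204.04759.
\bibitem{Lar} M. Larsen, Most words are geometrically almost uniform, arXiv:1908.07287.
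\bibitem{LST} M. Larsen, A. Shalev and P. H. Tiep, The probabilistic Waring problem for finite simple groups, \emph{Ann. of Math.} 190 (2019).
\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).
\bibitem{Nar} H. Narayanan, \emph{Submodular functions and electrical networks}, North-Holland, 1997.
\bibitem{Nica} A. Nica, On the number of cycles of given length of a free word in several random permutations, \emph{Random Structures Algorithms} 5 (1994).
\bibitem{Pud} D. Puder, Primitive words, free factors and measure preservation, \emph{Israel J. Math.} 201 (2014).
\bibitem{PP} D. Puder and O. Parzanchevski, Measure preserving words are primitive, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{Sho} Y. Shomroni, Polymatroids on free groups (with an appendix joint with N. Ta Shma), arXiv:2612.51137.
\end{thebibliography}

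\end{document}
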